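# The fundamental groups of symplectically aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For n ≥ 2, a finitely presented group π is the fundamental group of a closed symplectically aspherical 2n-manifold if and only if some a ∈ H²(π;ℝ) has aⁿ ≠ 0. This follows from a realization theorem for homology classes by symplectic manifolds, in which both the fundamental group and the symplectic class are prescribed.

## 1. Introduction

A symplectic form on a closed connected manifold X is *aspherical* if it vanishes on π₂(X). Equivalently, its class is pulled back from H²(π₁X;ℝ). If dim X = 2n, the group π₁X therefore has a degree two class a with aⁿ ≠ 0.

Following Gompf [Go], Ibáñez, Kędra, Rudyak and Tralle [IKRT] asked which groups occur, in which dimensions, and which occur with π₂ ≠ 0. The first question is also Question 6.1 of the survey [KRT2].

**Previous results.** The paper [IKRT] realizes certain lattices, extensions and amalgams. It shows that the dimension can always be lowered to four, and it gives sufficient conditions for realizability with π₂ ≠ 0.

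The strongest general results I know are those of Kędra, Rudyak and Tralle [KRT1]. A finitely generated abelian group occurs exactly when it is ℤ² or has rank at least four. They also realize Γ × π₁(Σ_g), g > 0, when Γ is finitely presented and some epimorphism from a surface group onto Γ is nonzero on real H². Kähler and cohomologically symplectic variants are studied in [DDJ1, DDJ2].

In a different direction, Fine and Panov [FP] proved that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold. Their theorem prescribes neither the fundamental group nor the symplectic class.

**New results.**

**Theorem A.** *Let n ≥ 2 and let Y be a connected CW complex with finitely presented fundamental group. Let a ∈ H²(Y;ℚ) and z ∈ H₂ₙ(Y;ℚ) satisfy ⟨aⁿ,z⟩ > 0. Then there are a closed connected symplectic 2n-manifold (X,ω) and a map f: X → Y such that*

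- *f induces an isomorphism of fundamental groups;*
- *f\*a = [ω];*
- *f⁎[X] is a positive multiple of z.*

**Theorem B.** *For a group π and n ≥ 2, the following are equivalent.*

1. *π is the fundamental group of a closed symplectically aspherical 2n-manifold.*
2. *π is the fundamental group of such a manifold with π₂ ≠ 0.*
3. *π is finitely presented and some a ∈ H²(π;ℝ) has aⁿ ≠ 0.*

So the symplectically aspherical groups are exactly the fundamental groups of closed orientable surfaces of positive genus and the finitely presented groups having a degree two class with nonzero square. The invariant ν(π) of [IKRT], the largest n for which π occurs in dimension 2n, is the largest n for which some aⁿ is nonzero.

If π occurs in dimension 2n ≥ 4, then so do π ∗ H and π × H for every finitely presented H. Taking π to be a product of two cocompact Fuchsian triangle groups and H = ℤ gives examples with b₁ = 1, the case left open in [KRT2, §6].

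**Corollary C.** *Every closed connected oriented manifold N of dimension 2n ≥ 4 receives a map f of positive degree from a closed symplectic manifold (X,ω) that is an isomorphism on π₁. If a ∈ H²(N;ℚ) has ⟨aⁿ,[N]⟩ > 0, one can also arrange [ω] = f\*a.*

*Proof of Theorem B and Corollary C from Theorem A.* The implications (2) ⇒ (1) ⇒ (3) are clear. Assume (3), and choose z ∈ H₂ₙ(π;ℚ) with ⟨aⁿ,z⟩ > 0. By density we may take a rational.

Let Y be the wedge of Bπ with r > b₂(π) copies of ℂPⁿ. Apply Theorem A to a, extended by zero, and to z + Σ[ℂPⁿ]. The resulting form is aspherical. The generators of H² of the projective spaces pull back to classes uᵢ with uᵢⁿ ≠ 0 and uᵢuⱼ = 0 for i ≠ j. These classes are linearly independent, so b₂(X) > b₂(π). Hopf's exact sequence gives π₂(X) ≠ 0.

For Corollary C, take Y = N if a is given. Otherwise take Y = N ∨ ℂPⁿ, the hyperplane class, and z = [N] + [ℂPⁿ], and then collapse ℂPⁿ. ∎

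**Method.** We construct a family of surfaces in Y that sweeps out z, and on which a is a class from the base plus the dual of a multisection with trivial normal bundle. Its existence rests on the generalized Madsen–Weiss theorem of Galatius and Randal-Williams [GRW]. By induction the base can be made symplectic. Thurston's construction [Th], with extra area added along the multisection as in symplectic inflation, then gives exactly the class a. Finally, braid group symmetries of the family let us kill the unwanted part of π₁ by four-dimensional surgeries.

**Conventions.** Homology is rational unless stated otherwise. Line bundles are hermitian. Spaces are replaced by CW approximations when needed. A map is *acyclic* if its homotopy fibres have the integral homology of a point. Normal closure is written ⟨⟨ ⟩⟩.

Surfaces are compact and oriented. A surface is *one-holed* if it is connected and has exactly one boundary circle. *Adding trivial handles* to a surface with a map means taking a connected sum with tori and precomposing the map with their collapse.

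## 2. Two elementary lemmas

The first lemma removes crossings by adding handles, a device also used in [ABKP].

**Lemma 1.** *Let F be a connected surface and c: F # gT² → F the collapse.*

*(a) Given a path between distinct boundary points of F, for all large g there is a properly embedded arc whose image under c is homotopic to it rel endpoints.*

*(b) Given finitely many γᵢ ∈ π₁F and an integer r, for all large g the group c⁎⁻¹⟨⟨γᵢ⟩⟩ is normally generated by the fundamental groups of finitely many one-holed subsurfaces of genus at least r. These need not be disjoint.*

*Proof.* Up to isotopy the positions of the handles are irrelevant. Represent the path, or each loop, by a generic immersion with at least one double point. Put a handle at each double point and route one branch over it. This proves (a).

In (b), each loop becomes a simple curve meeting the meridian of one of its handles once. A neighbourhood of these two curves is a one-holed torus. These tori and the added tori normally generate the required group. Finally, add further handles inside each of them to raise the genus. ∎

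Let Br₅ be the braid group with generators σ₁,…,σ₄. Put 𝔅 = [Br₅,Br₅] and β = σ₁σ₂⁻¹. The group 𝔅 maps onto the alternating group Alt₅.

**Lemma 2.** *(a) 𝔅 is finitely generated, perfect, and normally generated by β.*

*(b) Let G be a group and m ≥ 5. The commutator subgroup of G ≀ Symₘ is generated by Altₘ and the elements (γ,γ⁻¹,1,…,1), with γ in any generating set of G.*

*Proof.* (a) The first two assertions are due to Gorin and Lin [GL]. Imposing σ₁ = σ₂ identifies all the σᵢ, so β normally generates 𝔅 in Br₅. Since σ₄ commutes with β and generates Br₅/𝔅, conjugation by elements of 𝔅 suffices.

(b) The subgroup generated contains

[(γ,γ⁻¹,1,…), (γ′,1,γ′⁻¹,…)] = ([γ,γ′],1,1,…).

By conjugation it contains [G,G]ᵐ. Hence it is the kernel of the natural map G ≀ Symₘ → Gᵃᵇ × ℤ/2. Its generators lie in the commutator subgroup. ∎

## 3. A surgery that preserves the symplectic class

Lefschetz fibrations with one singular fibre, built from commutator relations, appear in [KO]. We use a version with boundary.

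**Lemma 3.** *There is an integer g₀ with the following property. Let P and Q be one-holed surfaces of genus at least g₀ with area forms, and let λ be any primitive of the product form on U = P × Q. Then there is a compact exact symplectic 4-manifold (V,dλ_V) that agrees with (U,λ) near the boundary, and such that the projection ∂V = ∂U → Q extends to a π₁-isomorphism V → Q.*

*Proof.* The mapping class group of a one-holed surface of genus three is perfect [Ko]. So there is an integer s such that, in every genus at least three, the inverse of a nonseparating Dehn twist is a product of s commutators. Put g₀ = max(3, s+1).

Choose a chain of curves c₁,…,c₂ₚ with regular neighbourhood P, and let τᵢ be the positive twist about cᵢ. The product x = τ₁⋯τ₂ₚ takes cᵢ to cᵢ₊₁. A relation

τ₁ [u₁,v₁]⋯[uₛ,vₛ] [x,1] = 1,

padded with trivial commutators, defines a Lefschetz fibration V → Q with fibre P and one critical point. It is trivialized near its whole boundary. Every cᵢ is freely homotopic in V to the vanishing cycle c₁. Thus π₁P dies in V, and π₁V ≅ π₁Q.

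We first construct a model form, ignoring the given areas. Choose Liouville forms λ_P and λ_Q, with c₁ exact for λ_P. Near the singular fibre use the standard exact Lefschetz model [Sei, §1], and in local trivializations elsewhere use λ_P. Patch these by a partition of unity on Q. We get a 1-form Λ that equals λ_P near ∂V, such that dΛ is positive on the fibres and Kähler near the critical point. By the Thurston–Gompf argument [GS, §10.2], d(Λ + Cλ_Q) is symplectic for large C.

Multiply this form by a small ε > 0. By Moser's theorem, (P, εdλ_P) and (Q, εCdλ_Q) embed symplectically in the given P and Q as complements of collars. On their product, λ − ε(λ_P + Cλ_Q) is closed.

Since P and Q are one-holed, every class in H¹(P;ℝ) or H¹(Q;ℝ) has a representative supported in the interior. Composing the two embeddings with the symplectic flows dual to such representatives changes the class of the difference by any desired amount. So we may assume the difference is exact. Extend a primitive function of it over V, add its differential to ε(Λ + Cλ_Q), and replace the embedded product by V. ∎

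**Lemma 4.** *Let (X,ω) be closed, connected and symplectic, and let f: X → Y satisfy [ω] = f\*c₁(L) for a line bundle L. Suppose X contains a codimension zero symplectic product Z × P × Q, where Z is closed and connected and P, Q are one-holed of genus at least 2g₀. Suppose that on this product f is homotopic to a map factoring through Z.*

*Then one can change (X,ω,f) in an arbitrarily small neighbourhood of the product to obtain (X′,ω′,f′) with*

[ω′] = f′\*c₁(L),  f′⁎[X′] = f⁎[X],  π₁X′ = π₁X / ⟨⟨π₁P, π₁Q⟩⟩.

*The map f′⁎ on π₁ is induced by f⁎.*

*Proof.* Homotope f to factor through Z near the product. We first kill π₁P alone, assuming only that both genera are at least g₀. Put U = P × Q.

Choose a connection on f\*L that, near Z × U, is pulled back from Z and has Chern form ω_Z. If α is its Chern form on X, then ω − α = dμ for some μ. By the Künneth formula, on Z × U we can write

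μ = λ + μ_Z + dφ,

where λ is a primitive of the form on U, μ_Z is a closed form on Z, and φ is a function.

Apply Lemma 3 to this λ and replace Z × U by Z × V. Extend f and the connection by pullback from Z. Extend μ by λ_V + μ_Z + dφ′, where φ′ = φ near the boundary. Then ω′ = α′ + dμ′ equals ω_Z + dλ_V on Z × V. It is symplectic and has the required class.

The difference f′⁎[X′] − f⁎[X] comes from Z, so it vanishes for dimension reasons. The group π₁∂U surjects onto both π₁U and π₁V = π₁Q. Van Kampen's theorem therefore gives π₁X′ = π₁X/⟨⟨π₁P⟩⟩.

Now choose disjoint one-holed P₁,P₂ ⊂ P of genus at least g₀ whose fundamental groups normally generate π₁P, and likewise Q₁,Q₂ ⊂ Q. Apply the construction to the four disjoint blocks P₁×Q₁, P₂×Q₂, Q₁×P₂ and Q₂×P₁, each time killing the first factor. ∎

## 4. The inductive statement

Fix n ≥ 1 and the following data.

- A connected complex Y with finitely generated π₁, and a line bundle L on Y. Put a = c₁(L).
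- A connected complex A with perfect π₁, a one-holed surface Θ (possibly a disc), and a π₁-surjective map h: Θ → A. Its boundary loop t: S¹ → A is required to normally generate π₁A.
- A finite connected complex Y₀ with a line bundle L₀, and a map j: Y₀ × A → Y such that j\*L is isomorphic to the pullback of L₀. The group π̄ = π₁Y/⟨⟨j⁎π₁A⟩⟩ is required to be finitely presented.
- A class z ∈ H₂ₙ(Y₀) with ⟨c₁(L₀)ⁿ,z⟩ > 0. We write j⁎z for its image in Y.

Let (X,ω) be a symplectic 2n-manifold with a map f to Y. An *ordinary cap* is a codimension zero symplectic product Z × Θ ⊂ X, with Z closed and connected, on which f is homotopic to j∘(g×h) for some g: Z → Y₀. For n = 1 only, we also allow *null caps*: one-holed subsurfaces of genus at least 2g₀ on which f is null-homotopic. In either case we write a cap as Zₖ × Θₖ. Caps may intersect.

**Proposition 5.** *There are a closed connected symplectic 2n-manifold (X,ω), a π₁-surjective map f: X → Y, and finitely many caps Zₖ × Θₖ, at least one of them ordinary, such that*

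- *[ω] = f\*a, and f⁎[X] is a positive multiple of j⁎z;*
- *f induces an isomorphism π₁X/⟨⟨π₁Θₖ : all k⟩⟩ → π̄.*

*Proof of Theorem A from Proposition 5.* Take a finite connected subcomplex of Y carrying z and generators of π₁Y. Attach finitely many 2-cells so that its map to Y becomes a π₁-isomorphism. We may thus assume Y finite. After rescaling, a = c₁(L) for some L. Apply the proposition with Y₀ = Y, with A a point and with Θ a disc. Since n ≥ 2, there are no null caps. ∎

*Proof of Proposition 5 for n = 1.* Represent a positive multiple of j⁎z by a closed connected surface. Make the map π₁-surjective by connected sums with tori mapped through loops. Then take a connected sum with the double of Θ, mapped by j(y₀,h(·)) on both halves, performing the sum in the negatively oriented half. The other half is an ordinary cap. Call its complement X°.

The group π₁X° surjects onto π₁Y, and π̄ is finitely presented. So the kernel of π₁X° → π̄ is normally generated by ∂X° and finitely many loops that are null-homotopic in Y. Lemma 1(b), applied to these loops, supplies the null caps. Finally choose an area form of the correct total area. ∎

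From now on n ≥ 2, and we assume Proposition 5 for n − 1 and all data.

## 5. Families of surfaces

### 5.1 Definitions

Let W → Y and W₀ → Y₀ be the unit circle bundles of L and L₀. The map j lifts to an S¹-equivariant map ĵ: W₀ × A → W. Let u be either the loop t or the constant loop ∗ at t(1). For y ∈ W₀ put

ℓ_y(θ) = ĵ(θy, u(θ)),  θ ∈ S¹.

Let F be a connected surface with d ≥ 1 boundary circles. They have parametrized collars, and each is oriented as the boundary of a surface capping it off. Let Diff(F) consist of the orientation-preserving diffeomorphisms that permute the collars and respect their parametrizations.

Consider tuples (φ,y₁,…,y_d), where yᵢ ∈ W₀ and φ: F → W is π₁-surjective and equals ℓ_{yᵢ} on the i-th circle. Let 𝓜ᵘ(F) be the homotopy quotient of the space of such tuples by Diff(F) × S¹. Recording the yᵢ gives a fibration

𝓜ᵘ(F) → 𝓒_d := W₀ᵈ // (Sym_d × S¹).

A *family* over M is a map M → 𝓜ᵘ(F). It amounts to a line bundle κ on M, an F-bundle, and fibrewise data (φ,yᵢ) in which W and W₀ are replaced by the circle bundles of Hom(κ,L) and Hom(κ,L₀). Put b = c₁(κ).

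**Closing up.** If u = t, fill each boundary circle with Θ, mapped to Y by j(ȳᵢ,h(·)), where ȳᵢ ∈ Y₀ is the image of yᵢ. If u = ∗, fill it with a disc mapped to a point. We obtain a bundle of closed surfaces p: E → M and a map f: E → Y.

The fillings form the product of a d-sheeted cover Σ → M with the filling surface. Let [Σ] ∈ H²(E) be the pullback of the orientation class of the filling surface modulo its boundary. Then [Σ]² = 0.

Outside the fillings, φ is a unit section of Hom(p\*κ, f\*L). On a filling, ĵ(yᵢ,·) trivializes this bundle, and in this trivialization φ has boundary value θ. Hence

f\*a = p\*b + [Σ].  (1)

Let sw: Hₖ(M) → Hₖ₊₂(Y) be the bundle transfer to Hₖ₊₂(E) followed by f⁎. It gives the class swept out by the family. By (1),

⟨aⁿ, sw ζ⟩ = nd ⟨bⁿ⁻¹, ζ⟩  for ζ ∈ H₂ₙ₋₂(M).  (2)

**Gluing.** Let J be a connected surface with r incoming and some outgoing boundary circles. Let ψ = (ψ₁,ψ₂): J → S¹ × A equal (θ,u(θ)) on incoming circles and (θ,t(θ)) on outgoing ones.

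Take r copies of F. For each i, glue a copy of J to the r copies of the i-th circle and map it by ĵ(ψ₁yᵢ,ψ₂). This defines a map 𝓜ᵘ(F) → 𝓜ᵗ(F′) that preserves κ and covers a map of the spaces 𝓒.

Closing J with the corresponding fillings gives a class [Ĵ] ∈ H₂(A). The new swept class is r times the old one, plus the image under j of a cross product with [Ĵ]. So if [Ĵ] = 0, gluing multiplies sw by r. Adding trivial handles does not change sw.

### 5.2 Two results from homotopy theory

Let **T** = MTSO(2). Its rational homotopy lies in even degrees ≥ −2, and π₋₂**T** = ℤ.

The Pontryagin–Thom construction assigns to a closed oriented 1-manifold C with a map to W a point PT(C) of Ω^{∞−1}(**T** ∧ W₊). It assigns a null-homotopy of PT(C) to a surface in W bounding C, and a point of Ω^∞(**T** ∧ W₊) to a closed surface. It works in families and is natural in W [GMTW]. For a bundle of closed surfaces over M with a map to Y, sw is the composite

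Hₖ(M) → Hₖ(**T** ∧ Y₊) → Hₖ₊₂(Y)  (3)

of the Pontryagin–Thom map and the Thom class.

**Fact I** ([GRW, Theorem 1.5], in dimension two, for the structure BSO(2) × W → BO(2)). *Let W be connected with finitely generated π₁, and let C → W be nonempty and null-bordant. Consider the moduli space of connected surfaces bounding C, with a π₁-surjective extension of the map to W. Form its telescope under adding a trivial handle next to each boundary circle. The Pontryagin–Thom map from this telescope to the space of null-homotopies of PT(C) is acyclic.*

The cited theorem stabilizes at one boundary circle. The stabilizations at the other circles commute with it and act by equivalences on the target, so this version follows by passing to the colimit.

**Fact II.** *Let W₀ be connected with finitely generated π₁. For all large d, the homotopy fibre of the Pontryagin–Thom map from W₀ᵈ // Sym_d to the degree d component of Ω^∞Σ^∞W₀₊ has finitely generated π₁ and vanishing reduced integral homology in degrees at most 2n.*

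*Proof.* The map is acyclic in the limit d → ∞, by the Barratt–Priddy–Quillen–Segal theorem [Seg] and the acyclic form of the group completion theorem [RW]. By [Kr, Theorem D], applied to discs of large dimension with labels in W₀, stabilization is an isomorphism on Hᵢ with abelian local coefficients for i ≤ (d−2)/3.

So the universal abelian cover of the source maps to the universal cover of the target by an integral homology isomorphism, in a range growing with d. The Serre spectral sequence gives the vanishing.

In particular π₁ of the fibre is perfect. It is a central extension of the commutator subgroup of π₁W₀ ≀ Sym_d, which is finitely generated by Lemma 2(b). A perfect central extension is generated by any lifts of generators of the quotient. ∎

### 5.3 A family that sweeps out z

**Proposition 6.** *There are a surface F with d ≥ 2 boundary circles, a family M → 𝓜\*(F) over a finite connected complex, and a class ζ ∈ H₂ₙ₋₂(M) such that sw ζ is a positive multiple of j⁎z. Moreover, if Π is the image of π₁M in π₁𝓜\*(F) and K is the kernel of π₁𝓜\*(F) → π₁𝓒_d, then*

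Π ⊂ [Π,Π]·[K,K].  (4)

*Proof.* We first solve the corresponding stable homotopy problem over ℙ = ℂPⁿ⁻¹, with κ = 𝒪(1), and then realize the solution by surfaces.

*The stable problem.* Let 𝒲 → ℙ and 𝒲₀ → ℙ have as fibres over q the circle bundles of Hom(κ_q,L) and Hom(κ_q,L₀). The total space 𝒲 is also the unit sphere bundle of L^{⊕n} over Y, whose Euler class aⁿ is nonzero. The same holds for 𝒲₀, on which c₁(L₀) = b. The Gysin sequences give:

- (G1) H₂ₙ₋₂(𝒲₀) → H₂ₙ₋₂(ℙ) is nonzero;
- (G2) H₂ₙ₋₁(𝒲) → H₂ₙ₋₁(Y) is injective;
- (G3) the image of H₂ₙ(𝒲) in H₂ₙ(Y) is the kernel of ⟨aⁿ,·⟩.

For a spectrum **E** and a bundle 𝒱 → ℙ, let **E**⟨𝒱⟩ be the spectrum of sections of the bundle of spectra **E** ∧ (𝒱_q)₊. Poincaré duality for parametrized spectra [MS, §19.6] and the Thom isomorphism give

πᵢ**E**⟨𝒱⟩ ⊗ ℚ ≅ ⊕ᵣ πᵣ**E** ⊗ H_{i−r+2n−2}(𝒱),  (5)

naturally in **E** and 𝒱.

The identity map of the circle has a Pontryagin–Thom element χ ∈ π₋₁(**T** ∧ S¹₊). Smashing with χ and applying (θ,y) ↦ ĵ(θy,∗) defines

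∂: **S**⟨𝒲₀⟩ → Σ**T**⟨𝒲⟩,

where **S** is the sphere spectrum. Fibrewise, ∂ takes the Pontryagin–Thom point of a configuration (yᵢ) to that of the circles ℓ_{yᵢ}. After projecting 𝒲 to ℙ × Y these circles become constant, so the disc provides a null-homotopy of the projected map ∂.

Rationally, χ is a multiple of the product of the bottom class of **T** with [S¹]. So the image of π₀**S**⟨𝒲₀⟩ under ∂ lies rationally in the summand π₋₂**T** ⊗ H₂ₙ₋₁(𝒲) of (5). It projects to zero in H₂ₙ₋₁(Y). By (G2), this image is torsion.

Let 𝒢 be π₀ of the homotopy fibre of ∂. An element e ∈ 𝒢 is represented by a section s together with a null-homotopy of ∂s. Its *degree* is the fibrewise degree of s. By (G1) and the preceding paragraph, 𝒢 has elements of arbitrarily large positive degree.

Project the null-homotopy to Y and join it with the one given by discs. This gives a map ℙ → Ω^∞(**T** ∧ Y₊). Let sw(e) ∈ H₂ₙ(Y) be the image of [ℙ] under (3). The map sw: 𝒢 → H₂ₙ(Y) is a homomorphism, since the construction comes from a map of spectra. The elements of 𝒢 coming from π₀**T**⟨𝒲⟩ have degree zero. By (5) and (G3), their images under sw span the kernel of ⟨aⁿ,·⟩.

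*Realization.* Let e have large degree d. Form the homotopy pullback S → ℙ, along s, of the fibrewise version of the map in Fact II. Then [ℙ] lifts to H₂ₙ₋₂(S). Since ℙ is simply connected, π₁S is finitely generated and perfect.

Over S we have a family of d circles ℓ_{yᵢ}, and e supplies a null-homotopy of its Pontryagin–Thom map. Form the homotopy pullback M_∞ → S, along this section, of the fibrewise version of the map in Fact I. The map M_∞ → S is acyclic.

Choose a finite connected complex M → M_∞ that carries a lift ζ of [ℙ] and whose fundamental group surjects onto π₁S. By compactness, M maps into a finite stage of the telescope. This gives a family M → 𝓜\*(F). Up to trivial handles, the Pontryagin–Thom map of its closed-up bundle is homotopic to the one pulled back from ℙ. Hence sw ζ = sw(e).

To prove (4), take a generator μ of π₁M. As π₁S is perfect, μ = μ′ν with μ′ ∈ [π₁M,π₁M] and ν trivial in π₁S. In π₁M_∞, the element ν comes from the fundamental group of the acyclic fibre, which is perfect. So ν is a product of commutators of loops that are trivial in π₁𝓒_d. The finitely many identities obtained in this way hold at a finite stage of the telescope. At that stage (4) holds.

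*Choice of e.* Take any e₀ of large degree. By its realization and (2), ⟨aⁿ,sw(e₀)⟩ > 0. So for some rational q > 0, the class q·j⁎z − sw(e₀) lies in the kernel of ⟨aⁿ,·⟩. For some integer k > 0, k times this class equals sw(ξ) with ξ of degree zero. Then e = ke₀ + ξ has large degree and sw(e) = kq·j⁎z. Realize this e. ∎

## 6. The inductive step

We enlarge the family of Proposition 6 twice. The aim is a finitely generated monodromy group that is normally generated by symmetries commuting with the original family.

### Step 1. Braiding the boundary circles

Let P₅ be a disc with five parametrized holes, and let w: P₅ → S¹ equal the parameter on each hole. Since t is null-homologous, there is a gluing surface (J,ψ) with five incoming circles of type ∗ and five outgoing circles of type t. We choose it so that the outgoing circles are the holes of a subsurface P₅ ⊂ J on which ψ = (w, t∘w). After a connected sum with a closed surface mapped to A, we have [Ĵ] = 0.

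Gluing gives a surface F₁ with m = 5d boundary circles and a family M → 𝓜 := 𝓜ᵗ(F₁). Put Γ = π₁𝓜. From now on Π ⊂ Γ is the image of π₁M, and K is the kernel of Γ → π₁𝓒ₘ. Property (4) persists, and sw ζ is multiplied by five. We remain free to add trivial handles to J outside P₅.

Consider the maps P₅ → S¹ with the same boundary values as w. Take their homotopy quotient by the diffeomorphisms that fix the outer boundary and permute the parametrized holes. This is a K(Br₅,1). Indeed, both the mapping space and the diffeomorphism group have contractible components. The mapping class group is an extension of Br₅ by the group ℤ⁵ of twists about the holes, and this ℤ⁵ acts simply transitively on the components of the mapping space. By the same argument, β is represented by a loop supported in a subdisc P₄ containing holes 1,…,4.

Let M′ → M be a finite connected cover over which the boundary circles of F are not permuted. Varying (P₅,w) in the first copy of J gives a family

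M′ × K(Br₅,1) → 𝓜.  (6)

In it, κ and the last point yₘ depend only on M′. Let ρ: Br₅ → Γ be the induced homomorphism.

**Claim.** *There is a finitely generated subgroup Γ₁ ⊂ Γ containing Π and ρ(𝔅), acting transitively on the boundary circles, such that*

Γ₁ ⊂ N·[K,K],  (7)

*where N is the normal closure of ρ(β) in Γ₁.*

*Proof.* At the base point (φ,y₁,…,yₘ) we have y₁ = … = y₅ =: y. Put G₀ = π₁(W₀,y). Paths from the yᵢ to y, constant for i ≤ 5, determine a surjection G₀ ≀ Symₘ → π₁𝓒ₘ.

Fix i ≥ 5, and fix γ in a finite generating set of G₀ that contains 1. Move yᵢ along its path and then along γ, deforming φ only near the i-th circle.

The surface F₁∖P₄ is connected and π₁-surjects onto W. So it contains a path, from a point of the outer boundary of P₄ where w = 1 to the point 1 of the i-th circle, whose image is a null-homotopic loop. There are finitely many pairs (i,γ). By Lemma 1(a), after adding enough trivial handles to J, we may take each of these paths to be an embedded arc.

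Deform φ, relative to P₄ and the boundary, to be constant on the arc. Then deform it to factor through ℓ_y on a regular neighbourhood of the union of P₄, the arc and the i-th circle. This neighbourhood is a disc with five holes, so it defines a homomorphism ρ_{i,γ}: Br₅ → Γ. All the deformations were constant on P₄, so ρ_{i,γ}(β) = ρ(β).

Let Γ₁ be generated by Π, ρ(𝔅) and the groups ρ_{i,γ}(𝔅). By Lemma 2(a), N contains all these copies of 𝔅.

The image of ρ_{i,γ}(𝔅) in π₁𝓒ₘ is that of the alternating group on {1,2,3,4,i}, conjugated by γ^{±1} in the i-th coordinate. By Lemma 2(b), these images generate the commutator subgroup of π₁𝓒ₘ. This gives transitivity.

By (4), the image of Π in π₁𝓒ₘ is perfect, so it lies in the image of N. Hence Γ₁ = N·(Γ₁∩K), and therefore [Γ₁,Γ₁] ⊂ N·[K,K]. Using (4) again gives Π ⊂ N·[K,K], which proves (7). ∎

### Step 2. Braiding five copies of the surface

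Put G = π₁W. The loop ℓ_y represents the product of t and the central class of a circle orbit. In G/⟨⟨ℓ_y⟩⟩ the element t is therefore central. The image of π₁A in this quotient is normally generated by t, so it is cyclic. It is also perfect, hence trivial. The orbit class then dies too. Thus

G/⟨⟨ℓ_y⟩⟩ = π̄.  (8)

Attach a cylinder, mapped through ℓ_{yᵢ}, to each boundary circle of F₁. Arrange that the map has constant value ℓ_{yᵢ}(1) on a disc in the cylinder, and remove that disc. Call the new circles *necks*, the other boundary circles *outer*, and the resulting surface F♭.

By (8), the kernel of π₁F♭ → π̄ is normally generated by the outer circles and finitely many loops that are trivial in G. Include the necks among these loops and apply Lemma 1(b), adding equally many trivial handles to each cylinder. At the base point of 𝓜, we obtain finitely many one-holed subsurfaces Dₗ ⊂ F♭ such that:

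- (D1) φ is null-homotopic on each Dₗ;
- (D2) the normal closure of the groups π₁Dₗ contains the necks, and together with the outer circles it normally generates the kernel of π₁F♭ → π̄.

Define 𝓜♭ → 𝓒ₘ as in §5.1 for F♭. Here the necks are parametrized, are permuted together with their outer circles, and are mapped to the points ℓ_{yᵢ}(1). Attaching the cylinders gives a map 𝓜 → 𝓜♭ over 𝓒ₘ.

Let K̃ be the fundamental group of the fibre of 𝓜♭ → 𝓒ₘ. By (D1), φ can be deformed rel boundary to be constant on Dₗ. So every Dehn twist in Dₗ is the monodromy of an element of K̃.

Let 𝒟 be the space of five ordered disjoint round discs in the open unit disc of S² = ℂ ∪ {∞}. Put

𝓝 = ((fivefold fibre product of 𝓜♭ over 𝓒ₘ) × 𝒟) / Sym₅.

A point of 𝓝 gives five surfaces with the same points yᵢ. For each i, join their five i-th necks by a *hub*: the sphere minus the five discs, mapped to the point ℓ_{yᵢ}(1). This defines a family of type t over 𝓝. Call its fibre F₂.

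The diagonal, and the inclusion of the fibre over a point of 𝓒ₘ, give homomorphisms

δ: Γ × Br₅ → π₁𝓝  and  K̃⁵ ⋊ Br₅ → π₁𝓝,

which agree on Br₅. We use the same names for elements of K̃⁵ ⋊ Br₅ and their images. For x ∈ K̃, write xᵣ for x in the r-th factor. Every element of δ(K) has the form x₁x₂x₃x₄x₅.

For a finite set Ξ ⊂ K̃ containing 1, let U_Ξ ⊂ π₁𝓝 be generated by the groups x₅𝔅x₅⁻¹ with x ∈ Ξ. Since β commutes with x₅, each of these groups contains β and is normally generated by it. So U_Ξ is finitely generated and is the normal closure of β in itself.

For x, x′ ∈ Ξ, the group U_Ξ contains all xᵣxₛ⁻¹. As in Lemma 2(b), it then contains all [x,x′]ᵣ. Hence any given element of δ([K,K]) lies in U_Ξ once Ξ is large enough.

Using (7), choose Ξ so that each of finitely many generators of δ(Γ₁) lies in δ(N)·U_Ξ. Also include in Ξ elements whose monodromies are the Dehn twists about a standard system of generating curves of each Dₗ. Put

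Γ₂ = ⟨δ(Γ₁), U_Ξ⟩.

This group is finitely generated, it permutes the hubs transitively, and it is normally generated by δ(ρ(β)) and β.

### Step 3. The symplectic base

We apply the induction hypothesis to the following data.

- The target is the connected covering space 𝓝′ of the base component of 𝓝 with fundamental group Γ₂, equipped with the line bundle κ.
- The auxiliary space is A′ = K(𝔅,1) × K(𝔅,1).
- The map M′ × A′ → 𝓝′ is obtained from (6) and the diagonal. The first copy of 𝔅 acts through ρ, and the second braids the five surfaces.
- The homology class is the transfer ζ′ ∈ H₂ₙ₋₂(M′) of ζ. By (2), ⟨bⁿ⁻¹,ζ′⟩ > 0.

The group 𝔅 × 𝔅 is finitely generated and perfect. It is normally generated by (β,β), by the argument used for (8). So there is a π₁-surjective map to A′ from a one-holed surface of genus at least 2g₀ with boundary (β,β). This completes the data. By Step 2, the corresponding quotient group π̄ is trivial.

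We obtain a closed connected symplectic manifold (B,ω_B) of dimension 2n − 2, a π₁-surjective map B → 𝓝′, and caps Zₖ × Θₖ for 1 ≤ k ≤ r. They have these properties:

- [ω_B] = b;
- [B] maps to a positive multiple of the image of ζ′;
- every Θₖ has genus at least 2g₀;
- the groups π₁Θₖ normally generate π₁B.

### Step 4. The symplectic total space and the surgeries

Pull the family back to B. In every hub, away from the unit disc and from ∞, add trivial handles forming disjoint one-holed surfaces T₁,…,Tᵣ of genus 2g₀. Let E° → B be the resulting smooth bundle. Let p: E → B and f: E → Y be its closing up.

The map f is π₁-surjective, already on a fibre. Along the diagonal, Step 2 is a gluing of five copies of F₁, and its closed-up gluing surface maps to A through Θ. So it multiplies sw by five. Hence f⁎[E] is a positive multiple of j⁎z.

Choose a 1-form λ on the fibre of E° with dλ > 0, having the same restriction to all boundary collars and, for each k, to all copies of Tₖ. To do this, prescribe λ on those pieces with a large integral over the boundary, and extend it over the connected remainder using Stokes' theorem.

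Patch the copies of λ in local trivializations by a partition of unity on B. This gives a 1-form Λ on E° that equals λ on the collars and on the Tₖ. For small ε > 0, the form p\*ω_B + εdΛ is symplectic on E° [Th].

Extend ελ from the collar to a 1-form λ′ on Θ. For small ε there is an area form η on Θ that equals dλ′ near the boundary and satisfies ∫_Θ(η − dλ′) = 1. Use p\*ω_B + η on Σ × Θ. We obtain a symplectic form ω on E, and by (1)

[ω] = p\*b + [Σ] = f\*a.

The components of Σ × Θ are ordinary caps.

The hubs form an m-sheeted cover B̃ → B, which we embed in E using the points ∞. Over each cap Zₖ × Θₖ of B, this cover has a section on which f is homotopic to a map factoring through Zₖ. Over a null cap any sheet will do. Over an ordinary cap take the m-th hub, since yₘ depends only on M′.

These sections give disjoint symplectic products Zₖ × Θₖ × Tₖ in E, all disjoint from Σ × Θ. Apply Lemma 4 to each of them, and call the result (X,ω,f). As its caps take the components of Σ × Θ. Every assertion of Proposition 5 now holds except possibly the last.

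### Step 5. The fundamental group

Let Ḡ be π₁X modulo the groups π₁Θ of its caps. By Lemma 4, Ḡ is the quotient of π₁E by these groups and by the groups π₁Θₖ and π₁Tₖ of the surgery regions. We must show that f induces an isomorphism Ḡ → π̄.

Since the π₁Θₖ normally generate π₁B, the fundamental group of the fibre surjects onto Ḡ. The monodromy permutes the hubs transitively, so all copies of all the Tₖ die. Thus π₁F₂ surjects onto Ḡ, and the outer circles die.

Take the base point of B in an ordinary cap, and that of F₂ at ∞ in the m-th hub. The group π₁B̃ acts on Ḡ by conjugation. This action is induced by the based monodromy on π₁F₂. It therefore factors through the stabilizer of the m-th hub in Γ₂, onto which π₁B̃ surjects.

The loops in the surface factor of that ordinary cap die in Ḡ, so β acts trivially. The group U_Ξ lies in the stabilizer and is the normal closure of β in itself. Hence **U_Ξ acts trivially on Ḡ**. We use this twice.

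First, let c be one of the chosen curves in some Dₗ, and let x ∈ Ξ have the twist about c as its monodromy. Take a based loop that runs from the m-th hub into the r-th copy of F♭ and crosses c exactly once. For s ≠ r, the element xᵣxₛ⁻¹ ∈ U_Ξ multiplies this loop by a conjugate of c^{±1}. So c dies in Ḡ.

Thus every copy of every π₁Dₗ dies. By (D2), the necks die, and so do the fundamental groups of the hubs. Also by (D2), each of the five homomorphisms π₁F♭ → Ḡ factors through π̄.

Second, collapse each hub to a point. The result is five copies of one surface, glued along m points, and its fundamental group surjects onto Ḡ. That group is generated by the fundamental groups of the five copies and by the loops

eᵣₛ = α⁽ʳ⁾(α⁽ˢ⁾)⁻¹,  r ≠ s.

Here α runs over chosen paths from the m-th point to the other m − 1 points, and α⁽ʳ⁾ is its r-th copy.

The group 𝔅 ⊂ U_Ξ permutes the copies through Alt₅, which is 2-transitive. So the five copies have the same image in Ḡ. For fixed α, all the eᵣₛ also have the same image, and the identity e₁₂e₂₃ = e₁₃ shows that this image is trivial.

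Hence one copy of π₁F♭ surjects onto Ḡ, and this gives a surjection π̄ → Ḡ. Its composite with the map Ḡ → π̄ induced by f is the identity. Both maps are therefore isomorphisms. This proves Proposition 5, and with it Theorem A. ∎
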